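\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{fact}[lemm]{Fact}
\newtheorem{theoroman}{Theorem}
\renewcommand{\thetheoroman}{\Roman{theoroman}}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rema}[lemm]{Remark}
\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Optimal orbits of weakly hyperbolic one-dimensional maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a typical H\"older function is maximized by a periodic orbit, for real or complex one-dimensional maps whose pull-backs shrink at a sufficiently large polynomial rate. This happens for almost every real quadratic map. It fails, in every regularity class, for uncountably many quadratic maps with a mixing absolutely continuous invariant measure.
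\end{abstract}

\maketitle

\section{Introduction}

This paper is about ergodic optimization for one-dimensional maps with recurrent critical points. Given a continuous map $f$ of a compact metric space $X$ and a continuous function $\phi:X\to\R$, put
$$Q(\phi):=\max\{\nu(\phi):\nu\text{ an invariant probability measure}\},$$
where $\nu(\phi)=\int\phi\,d\nu$. A measure attaining the maximum is \emph{maximizing}. Hunt and Ott \cite{HO} conjectured that for a typical chaotic map and a typical function, the maximizing measure is \emph{periodic}, that is, supported on a periodic orbit. See \cite{YH} for the topological form of the conjecture and \cite{Jen} for a survey. For $\alpha\in(0,1]$, denote by $C^\alpha$ the Banach space of $\alpha$-H\"older functions on $X$. We say that $f$ has \emph{typical periodic optimization} (TPO) in $C^\alpha$ if every function in an open and dense subset of $C^\alpha$ has a unique maximizing measure, and this measure is periodic.

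For uniformly expanding maps, TPO is a theorem of Contreras \cite{Con}. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} simplified the proof and extended it to uniformly hyperbolic systems. These arguments need a H\"older sub-action and a closing lemma. A recurrent critical point puts both in question: inverse branches are not uniformly contracting, and on an interval a fold allows an orbit to be perturbed to one side only. Beyond uniform hyperbolicity, Li and Zhang \cite{LZ} treated expanding Thurston maps, which are postcritically finite. Hao, Huang, Jenkinson and Li treated almost every $\beta$-transformation \cite{HHJL1}, and studied joint typicality in the map and the function for stably hyperbolic systems \cite{HHJL2}. To our knowledge, none of the earlier results applies to a chaotic quadratic map with a recurrent critical point.

We first state our results for the quadratic family. For $a\in[0,2]$ put $f_a(x)=a-x^2$, and let $I_a$ be the interval of points with bounded orbit. For $a>1$, the \emph{core} of $f_a$ is $[f_a^2(0),f_a(0)]$.

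\begin{theoroman}\label{t:quadratic}
\
\begin{enumerate}
\item[1.] For Lebesgue almost every $a\in[0,2]$, the map $f_a:I_a\to I_a$ has TPO in $C^\alpha$ for every $\alpha\in(0,1]$.
\item[2.] For uncountably many $a$ the following hold. The map $f_a$ is topologically exact on its core and has a mixing absolutely continuous invariant probability measure. There are a polynomial $\phi$ and a non-atomic invariant measure $\mu$ such that, for every $\alpha\in(0,1]$, the measure $\mu$ is the unique maximizing measure of each function in a neighborhood of $\phi$ in $C^\alpha$.
\end{enumerate}
\end{theoroman}

Part 1 proves the H\"older form of the conjecture of Hunt and Ott for the quadratic family. Part 2 shows that the word ``typical'' cannot be dropped for the map, however chaotic it is. Since $\phi$ is a polynomial, the failure also occurs for $C^r$, $C^\infty$ and real analytic functions. The closest earlier example we know is a shift space without TPO, constructed by Huang, Jenkinson, Xu and Zhang \cite{HJXZ}.

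Part 1 comes from a result that needs no rate of growth of derivatives. A \emph{minimal set} is a nonempty compact invariant set in which every orbit is dense. A point belongs to one precisely when it is uniformly recurrent.

\begin{theoroman}\label{t:general}
Let $f:X\to X$ be one of the following.
\begin{enumerate}
\item[1.] A topologically exact $C^3$ interval map with non-flat critical points, all of whose cycles are hyperbolic repelling, and such that $|Df^n(v)|\to\infty$ for each critical value $v$.
\item[2.] The restriction to its Julia set $X$ of an at most finitely renormalizable polynomial of degree at least two, all of whose cycles are hyperbolic, and such that $|Df^n(v)|\to\infty$ for each critical value $v\in X$.
\item[3.] The restriction to its Julia set $X$ of a rational map of degree at least two without parabolic cycles, such that $\sum_n|Df^n(v)|^{-1}<\infty$ for each critical value $v\in X$.
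\end{enumerate}
If no critical point in $X$ is uniformly recurrent, then $f$ has TPO in $C^\alpha$ for every $\alpha\in(0,1]$.
\end{theoroman}

The maps in part 2 of Theorem~\ref{t:quadratic} are of the first type, so the assumption on recurrence cannot be removed. We do not decide whether it can be removed for Collet--Eckmann maps, or in the complex setting.

Our strategy rests on the discovery of Rivera-Letelier and Shen \cite{RS} that backward contraction makes pull-backs shrink faster than every polynomial, however slowly the derivatives at the critical values grow. They used this to estimate mixing rates. We use it in two opposite directions.

In the positive direction, shrinking lets us concatenate orbits at bounded cost. A maximizing measure therefore leads to a minimal set on which $\phi-Q(\phi)$ is a coboundary. If this set has no critical point, we build a sub-action that is only bounded on $X$ but is H\"older near the set. This is enough to run the argument of \cite{Con,HLMXZ}. What remains are the finitely many minimal sets that contain a critical point. A similar reduction to the orbit of the discontinuity is made in \cite{HHJL1}.

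In the negative direction, we take a quadratic map that acts on its postcritical set like an irrational rotation, and show that $|Df^n(v)|\to\infty$. Because of the fold, nearby orbits can gain phase with respect to the rotation but never lose it. We prove that the distance from any invariant measure to the rotation measure is bounded by a constant times its rate of gain. Small divisors cause polynomial losses in this estimate, and super-polynomial shrinking absorbs them.

\section{The Main Theorem and reduced statements}

\subsection{The Main Theorem}

Let $\sA$ be the class of maps $f:X\to X$ that are either topologically exact $C^3$ interval maps with non-flat critical points, or rational maps of degree at least two restricted to their Julia set, and that are uniformly expanding on each compact invariant subset of $X$ without critical points. Every map in $\sA$ is topologically exact.

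We write $|x-y|$ for the Euclidean or spherical distance. Balls are taken in $X$ in the real case, and in the sphere in the complex case. For $x\in X$, let $W_n(x,r)$ be the component of $f^{-n}(B(f^n(x),r))$ containing $x$. Following \cite{RS}, we say that $f$ satisfies the \emph{Polynomial Shrinking Condition with exponent $\beta$} if there are $r_0,C>0$ such that
$$\diam W_n(x,r_0)\le Cn^{-\beta}\quad\text{for all }x\in X\text{ and }n\ge1.$$

\begin{fact}[{\cite[Theorem A and \S2.1]{RS}}]\label{f:shrinking}
A map of any of the three types in Theorem~\ref{t:general} belongs to $\sA$ and satisfies the Polynomial Shrinking Condition with every exponent.
\end{fact}

An invariant measure is \emph{stably maximizing} in $C^\alpha$ if it is maximizing for all the functions in some nonempty open subset of $C^\alpha$.

\begin{main}
Let $\alpha\in(0,1]$, and let $f\in\sA$ satisfy the Polynomial Shrinking Condition with an exponent $\beta>1/\alpha$. Then exactly one of the following holds:
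\begin{enumerate}
\item[1.] $f$ has TPO in $C^\alpha$;
\item[2.] a minimal set containing a critical point supports a measure that is stably maximizing in $C^\alpha$.
\end{enumerate}
\end{main}

Theorem~\ref{t:general} follows at once from the Main Theorem and Fact~\ref{f:shrinking}.

\subsection{Reduced statements}

\subsubsection{Minimal sets without critical points}

\begin{theoalph}\label{t:noncritical}
Let $f$ and $\alpha$ be as in the Main Theorem, and let $\phi\in C^\alpha$. Suppose there are an infinite minimal set $K$ without critical points and a continuous function $h:K\to\R$ such that $\phi-Q(\phi)=h\circ f-h$ on $K$. Then $\phi$ is a limit in $C^\alpha$ of functions that have a periodic maximizing measure.
\end{theoalph}

\subsubsection{Rotation-like quadratic maps}\label{ss:rotation}

Let $a_3$ be the real root of $a(a-1)^2=1$. For $a\in[a_3,2]$ write $f=f_a$ and $c_n=f^n(0)$, so that $c_1=a$ and $c_2\le c_3\le0$. Let $X=[c_2,a]$ be the core. Define $b\ge0$ by $f(b)=-c_2$, and $b'<0$ by $f(b')=b$. Then $c_2<b'$ and $b<-c_2$. Put
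$$Y_1=[c_2,b'],\quad Y_2=[0,b],\quad Y_3=[-c_2,a],\quad Y=Y_1\cup Y_2\cup Y_3.$$
The set $X\setminus Y$ consists of the intervals $U=(b',0)$ and $U'=(b,-c_2)$, and
\begin{equation}\label{e:images}
f(Y_1)=[c_3,b],\qquad f(Y_2)=Y_3,\qquad f(Y_3)=[c_2,c_3].
\end{equation}

Form a circle from $[c_2,b]$ and $Y_3$ by gluing $b$ to $a$, and $-c_2$ to $c_2$. Its positive direction is to the right on $[c_2,b]$ and to the left on $Y_3$. Let $G$ be equal to $f$ on $Y$, and to $b$ on $U$. By \eqref{e:images}, $G$ is a continuous monotone circle map of degree one. Its rotation number $\rho(a)$ is continuous in $a$, with $\rho(a_3)=1/3$ and $\rho(2)=0$. Hence it takes every value in $(0,1/3)$. The comparison with a circle map having a flat piece is classical; see \cite{Boy}, and \cite{BM} for rotation numbers of interval maps.

Recall that $\rho$ is of \emph{bounded type} if for some $c>0$,
\begin{equation}\label{e:diophantine}
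\dist(n\rho,\mathbb Z)\ge c/|n|\quad\text{for every integer }n\ne0.
\end{equation}

\begin{theoalph}\label{t:LD}
If $\rho(a)$ is of bounded type, then $f:X\to X$ is topologically exact, all its cycles are hyperbolic repelling, and $|Df^n(c_1)|\to\infty$.
\end{theoalph}

\begin{theoalph}\label{t:stable}
If $\rho(a)$ is of bounded type, then there are a non-atomic invariant probability measure $\mu$ and a Lipschitz function $\chi:X\to\R$ with the following property. For each $\alpha\in(0,1]$ there is $C_\alpha>0$ such that, for every invariant probability measure $\nu$ and every $\psi\in C^\alpha$,
\begin{equation}\label{e:stable}
|\nu(\psi)-\mu(\psi)|\le C_\alpha\|\psi\|_\alpha\,\big(\nu(\chi)-\mu(\chi)\big).
\end{equation}
\end{theoalph}

Theorems \ref{t:noncritical}, \ref{t:LD} and \ref{t:stable} are proved in \S\S\ref{s:noncritical}, \ref{s:LD} and \ref{s:stable}, respectively.

\subsection{Proof of the Main Theorem}

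No critical point in $X$ is periodic. So a measure as in the second alternative is not periodic, and the alternatives exclude each other.

Suppose TPO fails. By Lemma~\ref{l:locking} below, there is a nonempty open set $\mathcal U\subset C^\alpha$ in which no function has a periodic maximizing measure. Distinct minimal sets are disjoint, so only finitely many of them, $K_1,\dots,K_m$, contain a critical point. Choose an invariant probability measure $\mu_i$ on each $K_i$.

For $\phi\in\mathcal U$, Lemma~\ref{l:subordination} gives a minimal set $K$ on which $\phi-Q(\phi)$ is a continuous coboundary. Every invariant measure on $K$ is maximizing, so $K$ is infinite. By Theorem~\ref{t:noncritical}, $K$ is one of the $K_i$. Thus the finitely many closed sets $\{\phi:\mu_i(\phi)=Q(\phi)\}$ cover $\mathcal U$, and one of them has nonempty interior. \qed

\subsection{Proof of Theorem~\ref{t:quadratic}}
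\

\partn{1} By \cite{Lyu,AM1,AM2}, for almost every $a$ one of two cases occurs. Either $f=f_a$ has a hyperbolic attracting cycle; or $f$ is at most finitely renormalizable, its cycles are repelling, $|Df^n(a)|\to\infty$, and its critical orbit is dense in a cycle of intervals.

In the first case, let $V$ be the component of the basin that contains $0$, let $s$ be its period, and let $T\subset V$ be the point of the attracting cycle. In the second case, let $V$ be the interior of the smallest restrictive interval (of $I_a$, if $f$ is not renormalizable), let $s$ be its period, and let $T\subset V$ be the core of $f^s|V$. In both cases $f^s(V)\subset V$, and $f^s|T$ has TPO. This is trivial in the first case, and follows from Theorem~\ref{t:general} in the second.

Let $H$ be the set of points of $f(I_a)$ whose orbit never enters $V$. Each ergodic measure is supported on $H$ or on the orbit of $T$. The map $f:H\to H$ is open and surjective, and it is uniformly expanding by Ma\~n\'e's theorem. Contreras' theorem \cite{Con} states that such a map has TPO for Lipschitz functions. Applying it to the $\alpha$-th power of an adapted metric gives TPO in $C^\alpha(H)$.

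The linear maps $\phi\mapsto\phi|_H$ and $\phi\mapsto\sum_{i<s}\phi\circ f^i|_T$ are continuous from $C^\alpha(I_a)$ to $C^\alpha(H)$ and $C^\alpha(T)$. They are surjective, because H\"older functions extend and $T$ is disjoint from $f^i(T)$ for $0<i<s$. Hence they are open. Each nonempty open subset of $C^\alpha(I_a)$ contains a smaller one on which $Q$ is always attained on $H$, or always on the orbit of $T$. It therefore contains a function with a periodic maximizing measure. Lemma~\ref{l:locking} now gives TPO.

\partn{2} There are uncountably many numbers of bounded type in $(0,1/3)$. Let $\rho(a)$ be one of them. By Theorem~\ref{t:LD} and \cite[Theorem I]{RS}, the map $f_a$ is topologically exact on its core and has a mixing absolutely continuous invariant probability measure.

The only ergodic measure outside the core is supported on the fixed point in $\partial I_a$. Extend $\chi$ to a Lipschitz function on $I_a$ that is large at this point. Then \eqref{e:stable} holds on $I_a$. In particular $\nu(\chi)>\mu(\chi)$ whenever $\nu\ne\mu$. A Lipschitz function is a limit of polynomials in $C^{1/2}$, so there is a polynomial $\phi$ with $\|\phi+\chi\|_{1/2}\le1/(2C_{1/2})$. If $\|\psi\|_\alpha\le1/(4C_\alpha)$ and $\nu\neq\mu$, then
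$$\mu(\phi+\psi)-\nu(\phi+\psi)\ge\tfrac14\big(\nu(\chi)-\mu(\chi)\big)>0.\qed$$

\section{Preliminaries}

In this section and the next, $f$ and $\alpha$ are as in the Main Theorem. We write $|\phi|_\alpha$ for the H\"older seminorm, $\|\phi\|_\alpha=\sup|\phi|+|\phi|_\alpha$, and $S_n\phi=\sum_{k<n}\phi\circ f^k$. Reducing $r_0$, we assume $2r_0<\diam X$.

\subsection{Pull-backs}

For $r\le r_0$ put
$$\omega(r):=\sup_{x\in X,\ n\ge1}\ \sum_{k=0}^n\big(\diam f^k(W_n(x,r))\big)^\alpha.$$
In the real case, a \emph{half} of $B(y,r)$ is an open interval of length $r$ that has $y$ as an endpoint.

\begin{lemm}\label{l:pullback}
The function $\omega$ is finite, and $\omega(r)\to0$ as $r\to0$. The set $f^n(W_n(x,r)\cap X)$ equals $B(f^n(x),r)\cap X$ in the complex case, and contains a half of $B(f^n(x),r)$ in the real case.
\end{lemm}

\begin{proof}
We have $f^k(W_n(x,r))\subset W_{n-k}(f^k(x),r)$. For fixed $j$, the diameter of $W_j(y,r)$ tends to $0$ with $r$, uniformly in $y$. As $\alpha\beta>1$, the first assertion follows by dominated convergence.

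The second is clear in the complex case. In the real case $W_n(x,r)\ne X$, because $f^n(X)=X$. So one of its endpoints is mapped by $f^n$ to a point at distance $r$ from $f^n(x)$.
\end{proof}

\subsection{Birkhoff sums}

\begin{lemm}\label{l:concatenation}
Let $\phi$ be continuous with $Q(\phi)=0$. Let $Z\subset X$ be nonempty, $N\ge1$ and $s\in\R$. Suppose that for each $y\in Z$ there are $y'\in Z$ and $1\le m\le N$ such that $f^m(y')=y$ and $S_m\phi(y')\ge s$. Then $s\le0$.
\end{lemm}

\begin{proof}
If $s>0$, taking preimages repeatedly gives arbitrarily long orbit segments on which the average of $\phi$ is at least $s/N$. A limit of the corresponding empirical measures contradicts $Q(\phi)=0$.
\end{proof}

The passage from an upper bound on Birkhoff sums to the second assertion of the next lemma is due to Morris \cite{Mor}.

\begin{lemm}\label{l:subordination}
Let $\phi\in C^\alpha$ with $Q(\phi)=0$. Then $S_n\phi(x)$ is bounded from above, uniformly in $n$ and $x$. Moreover, there are a minimal set $K$ and a continuous function $h:K\to\R$ such that $\phi=h\circ f-h$ on $K$.
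\end{lemm}

\begin{proof}
By exactness and Lemma~\ref{l:pullback}, there is $N$ such that $f^{n+N}(W_n(x,r_0)\cap X)=X$ for all $x$ and $n$. Lemma~\ref{l:concatenation} with $Z=X$ gives
$$S_n\phi(x)\le|\phi|_\alpha\,\omega(r_0)+N\sup|\phi|.$$

So $w:=\sup_{n\ge0}S_n\phi$ is a bounded Borel function, and $w\ge\phi+w\circ f$. If $\nu$ is maximizing, then equality holds $\nu$-almost everywhere. Hence $|S_n\phi|\le\sup w$ for all $n$, first almost everywhere and then, by continuity, on the support of $\nu$. Take a minimal subset $K$ of this support. The existence of $h$ is the theorem of Gottschalk and Hedlund, whose usual proof does not use invertibility.
\end{proof}

\subsection{Locking}

The following is due to Yuan and Hunt \cite{YH}; see also \cite{BZ}. It holds for every Lipschitz map of a compact metric space.

\begin{lemm}\label{l:locking}
If the functions having a periodic maximizing measure are dense in $C^\alpha$, then $f$ has TPO in $C^\alpha$.
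\end{lemm}

\begin{proof}
Suppose the measure $\nu_O$ on a periodic orbit $O$ is maximizing for $\phi$. Given $\psi\in C^\alpha$, solve $\psi-\nu_O(\psi)=w\circ f-w$ on $O$, and extend $w$ to $X$ with $\|w\|_\alpha\le C\|\psi\|_\alpha$, where $C$ depends on $O$ but not on $\psi$. The function $\psi-\nu_O(\psi)-w\circ f+w$ vanishes on $O$. So for every invariant $\nu$,
$$|\nu(\psi)-\nu_O(\psi)|\le C'\|\psi\|_\alpha\,\nu\big(\dist(\cdot,O)^\alpha\big).$$
If $\eps>0$ and $\|\psi\|_\alpha<\eps/C'$, then $\nu_O$ is the unique maximizing measure of $\phi-\eps\dist(\cdot,O)^\alpha+\psi$.
\end{proof}

\section{Minimal sets without critical points}\label{s:noncritical}

This section contains the proof of Theorem~\ref{t:noncritical}. We assume $Q(\phi)=0$ and extend $h$ continuously to $X$. Put $N_\delta:=\{x\in X:\dist(x,K)<\delta\}$.

In the real case, $K$ lies in the interior of $X$. Indeed, a preimage of an endpoint is an endpoint or a critical point. Since $f(K)=K$, an endpoint in $K$ would produce a periodic point in $K$.

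The map $f$ is uniformly expanding on $K$. So there are $\delta_1>0$, $C_1>1$ and $\lambda\in(0,1)$ with the following standard properties.
\begin{enumerate}
\item[(H1)] If $(x_{-k})_{k\ge0}$ is a backward orbit in $N_{\delta_1}$ and $y\in X$ satisfies $|y-x_0|\le\delta_1$, then $y$ has a backward orbit with $|y_{-k}-x_{-k}|\le C_1\lambda^k|y-x_0|$.
\item[(H2)] If $f^k(x)\in N_{\delta_1}$ and $|f^k(x)-f^k(y)|\le\delta_1$ for $0\le k\le n$, then $|f^k(x)-f^k(y)|\le C_1\lambda^{n-k}|f^n(x)-f^n(y)|$ for these $k$.
\item[(H3)] If $x_0,\dots,x_q=x_0$ are in $N_{\delta_1}$ and $\eta_k:=|f(x_k)-x_{k+1}|\le\delta_1$ for all $k$, then there is $p\in X$ with $f^q(p)=p$ and $\sum_{k<q}|f^k(p)-x_k|^\alpha\le C_1\sum_{k<q}\eta_k^\alpha$.
\end{enumerate}

\subsection{Excursions}

An orbit that leaves $K$ and comes back may pass through a fold, after which it can only be moved to one side. We close it up at a place where $K$ has points on both sides.

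\begin{lemm}\label{l:excursion}
For each $\eta>0$ there is $\delta>0$ such that, if $x$ and $f^n(x)$ are in $N_\delta$, then $S_n\phi(x)\le h(f^n(x))-h(x)+\eta$.
\end{lemm}

\begin{proof}
We choose a small $r>0$ first, and then a much smaller $\delta$. We write $o(1)$ for quantities that can be made arbitrarily small in this way, uniformly in $x$ and $n$.

In the real case $K$ is uncountable, so it has a point $z_0$ that it accumulates from both sides. Choose $z_-,z_+\in K\cap B(z_0,r/2)$ on opposite sides of $z_0$. There is $r'\in(0,r/2)$ such that, for every $y\in B(z_0,r')$, each half of $B(y,r)$ contains one of the balls $B(z_\pm,r')$. In the complex case, take any $z_0=z_\pm\in K$ and $r'=r/3$. By minimality, there is $L$ such that every orbit segment of length $L$ in $K$ visits each of the balls $B(z_0,r'/2)$ and $B(z_\pm,r'/2)$.

If $\delta$ is small, then for some $l\le L$ we have $f^{n+l}(x)\in B(z_0,r')$ and
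$$S_l\phi(f^n(x))=h(z_0)-h(f^n(x))+o(1).$$
Put $Z:=W_{n+l}(x,r)\cap X$. By Lemma~\ref{l:pullback}, $f^{n+l}(Z)$ contains $B(z,r')\cap X$ for $z=z_-$ or $z=z_+$.

Let $y\in Z$. Since $|y-x|^\alpha\le\omega(r)$, there is $y^*\in K$ with $|y-y^*|=o(1)$. Take a backward orbit of $y^*$ in $K$, and the corresponding backward orbit of $y$ given by (H1). For some $m\ge1$, bounded in terms of $r'$ and $L$, we have $y^*_{-m}\in B(z,r'/2)$ and $y_{-m}\in B(z,r')$. Moreover,
$$S_m\phi(y_{-m})=h(y^*)-h(y^*_{-m})+o(1)=h(x)-h(z_0)+o(1).$$
Choose $y'\in Z$ with $f^{n+l}(y')=y_{-m}$. Then $|S_{n+l}\phi(y')-S_{n+l}\phi(x)|\le|\phi|_\alpha\omega(r)$. Adding these estimates,
$$S_{n+l+m}\phi(y')\ge S_n\phi(x)-h(f^n(x))+h(x)-o(1).$$
Lemma~\ref{l:concatenation} completes the proof.
\end{proof}

\subsection{A sub-action}

Fix $\eps>0$ and put $\phi_1:=\phi-\eps\dist(\cdot,K)^\alpha$. The formula for $u$ below is a variant of the usual one for expanding maps \cite{Bou,CLT}.

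\begin{lemm}\label{l:subaction}
There are a bounded function $u:X\to\R$ and $\delta_2\in(0,\delta_1)$ such that $\bar\phi:=\phi_1+u-u\circ f$ is non-positive on $X$, vanishes on $K$, and is $\alpha$-H\"older on $N_{\delta_2}$.
\end{lemm}

\begin{proof}
Call a backward orbit $(x_{-k})_{k\ge0}$ \emph{admissible} if $\dist(x_{-k},K)\to0$, and define its \emph{value} as
$$\limsup_{n\to\infty}\big(h(x_{-n})+S_n\phi_1(x_{-n})\big).$$
Let $u(x)$ be the supremum of the values of the admissible backward orbits of $x$. Then $u\circ f\ge u+\phi_1$, and $u$ is bounded from above by Lemma~\ref{l:subordination}.

Applying (H1) to a backward orbit in $K$, we obtain a constant $C$ such that
\begin{equation}\label{e:lower}
u(x)\ge h(z)-C|x-z|^\alpha\quad\text{if }z\in K\text{ and }|x-z|\le\delta_1.
\end{equation}
By exactness, some iterate of $f$ maps $N_{\delta_1}$ onto $X$. So $u$ is bounded from below. By \eqref{e:lower} and Lemma~\ref{l:excursion} we have $u=h$ on $K$, so $\bar\phi$ vanishes there.

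Put $\eta=\eps\delta_1^\alpha/3$. Choose $\delta\in(0,\delta_1)$ as in Lemma~\ref{l:excursion}, and so small that $u\ge h-\eta$ on $N_\delta$. An admissible backward orbit of $x\in N_\delta$ that leaves $N_{\delta_1}$ has value at most
$$h(x)+\eta-\eps\delta_1^\alpha\le u(x)-\eta.$$
Thus $u(x)$ is the supremum over the admissible backward orbits contained in $N_{\delta_1}$. Applying (H1) to these gives $u(y)\ge u(x)-C|x-y|^\alpha$ whenever $|x-y|\le\delta_1$. So $u$ is $\alpha$-H\"older on $N_\delta$. It remains to choose $\delta_2$ with $N_{\delta_2}\cup f(N_{\delta_2})\subset N_\delta$.
\end{proof}

\subsection{Periodic orbits with a large gap}

For a periodic orbit $O$, put $D(O):=\sum_{p\in O}\dist(p,K)^\alpha$. Let $g(O)$ be the minimum of $\delta_2/2$ and of the distances between distinct points of $O$. Part 1 of the next proof is due to Bressaud and Quas \cite{BQ}, and part 2 follows \cite{Con,HLMXZ}.

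\begin{lemm}\label{l:gap}
For each $\tau\in(0,1)$ there is a periodic orbit $O$ with $D(O)\le\tau g(O)^\alpha$.
\end{lemm}

\begin{proof}
\partn{1} Partition $K$ into finitely many sets of diameter less than $\delta_1$, and let $P(n)$ be the number of itineraries of length $n$ of points of $K$. By submultiplicativity there is $s\ge0$ such that $e^{sn}\le P(n)\le e^{sn+o(n)}$. Given $m$, consider the directed graph whose vertices are the itineraries of length $m$, with an edge $w\to w'$ when $ww'$ is an itinerary.

Suppose this graph has no closed walk of length at most $2j$. Then a path with $j$ vertices has distinct vertices. It is determined by its set of vertices, because two vertices occurring in opposite orders would give a closed walk of length at most $2j$. Hence
$$e^{sjm}\le P(jm)\le\binom{P(m)}{j}\le\big(eP(m)/j\big)^j,$$
so $j\le e^{o(m)}$. Therefore there is a closed walk $w_0,\dots,w_l=w_0$ with $l\le e^{o(m)}$.

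Choose $x_i\in K$ with itinerary $w_iw_{i+1}$, indices modulo $l$. By (H2), the distance between $f^m(x_i)$ and $x_{i+1}$ is $O(\lambda^m)$. By (H3), there is a periodic orbit $O_0$ of period $q_0\le e^{o(m)}$ with $D(O_0)\le\lambda^{\alpha m}e^{o(m)}$.

\partn{2} Let $O$ have period $q$, and suppose $\tau g(O)^\alpha<D(O)<\tau(\delta_2/2)^\alpha$. Then there are $p\in O$ and $1\le j\le q/2$ with $|f^j(p)-p|^\alpha<D(O)/\tau$. By (H3), there is a periodic orbit $O'$ of period at most $q/2$ with $D(O')\le(1+C_1/\tau)D(O)$.

Starting from $O_0$, this step can be performed at most $\log_2q_0$ times. Throughout, $D$ stays below $\lambda^{\alpha m}e^{o(m)}$, which is less than $\tau(\delta_2/2)^\alpha$ for large $m$. So the process ends with the desired orbit.
\end{proof}

\subsection{Proof of Theorem~\ref{t:noncritical}}

We follow the last step of \cite{HLMXZ}, which only uses the regularity of $\bar\phi$ near $K$. Let $\Lambda\ge1$ be a Lipschitz constant of $f$, and let $C_2$ be a H\"older constant of $\bar\phi$ on $N_{\delta_2}$. Let $O$ be given by Lemma~\ref{l:gap} for a small $\tau$ chosen below. Write $q$ for its period and $g=g(O)$. Note that $O\subset N_{\delta_2/2}$. Put
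$$\phi_2:=\phi_1-\eps\dist(\cdot,O)^\alpha,\qquad\Psi:=\bar\phi-\eps\dist(\cdot,O)^\alpha,\qquad\kappa:=-\frac1q\sum_{p\in O}\bar\phi(p).$$
Then $0\le q\kappa\le C_2\tau g^\alpha$, and $-\kappa$ is the average of $\phi_2$ on $O$. We claim that every $x\in X$ has an integer $N\ge1$ with $S_N\Psi(x)\le-N\kappa$.

Define $r$ by $\eps r^\alpha=\kappa$. For small $\tau$ we have $r<g/(2\Lambda)$. If $\dist(x,O)\ge r$, take $N=1$. If $x\in O$, take $N=q$. Otherwise there is $p\in O$ with $0<|x-p|<r$. By (H2), there is a first time $n$ at which $|f^n(x)-f^n(p)|>g/(2\Lambda)$. For $k\le n$ we have $|f^k(x)-f^k(p)|\le g/2$, so this distance equals $\dist(f^k(x),O)$.

Let $m<n$ be the last time at which this distance is less than $r$. By (H2) and $\bar\phi\le0$, there is a constant $C_3$ independent of $\tau$ such that
$$S_{m+1}\Psi(x)\le S_{m+1}\bar\phi(p)+C_3r^\alpha\le-(m+1)\kappa+q\kappa+C_3\kappa/\eps.$$
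For $m<k<n$ we have $\Psi(f^k(x))\le-\kappa$. Finally, $\Psi(f^n(x))\le-\eps(g/2\Lambda)^\alpha$. Hence
$$S_{n+1}\Psi(x)+(n+1)\kappa\le(2+C_3/\eps)\,C_2\tau g^\alpha-\eps(g/2\Lambda)^\alpha.$$
The right-hand side is negative for small $\tau$, which proves the claim.

Since $u$ is bounded, the claim gives $\liminf_n\frac1nS_n\phi_2(x)\le-\kappa$ for every $x$. By the ergodic theorem, the periodic measure on $O$ is maximizing for $\phi_2$. As $\|\phi_2-\phi\|_\alpha=O(\eps)$ and $\eps$ is arbitrary, the theorem is proved. \qed

\section{Large derivatives for rotation-like maps}\label{s:LD}

In this section and the next we use the notation of \S\ref{ss:rotation}, with $\rho=\rho(a)$ of bounded type. We write $\T=\R/\mathbb Z$, and $\{s\}$ for the fractional part of $s$.

\subsection{Phases}\label{ss:phases}

By Poincar\'e's theorem, there is a continuous monotone map $\pi$ of degree one from our circle to $\T$, such that $\pi\circ G=\pi+\rho$. It is constant on $\overline U$, and we normalize it by $\pi(\overline U)=0$. We call $\pi(x)$ the \emph{phase} of $x$. Since $n\rho\ne0$ in $\T$ for $n\ge1$, the critical orbit stays in $Y$, and $c_n$ has phase $n\rho$.

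In particular the critical point is not attracted to a cycle. By Singer's theorem, all the cycles of $f$ are hyperbolic repelling. We also use that $f$ has no wandering intervals, and the Koebe and minimum principles for maps with negative Schwarzian derivative; see \cite{dMvS} for all of these.

If $s$ is not of the form $-j\rho$ with $j\ge0$, then $\pi^{-1}(s)$ is a single point of the circle, since otherwise it would contain a wandering interval of $f$. It follows that $\pi^{-1}(0)=\overline U$. It also follows that, for $j\ge0$, the set $\pi^{-1}(-j\rho)$ is the closure of an open interval $U_j$ that $f^j$ maps homeomorphically onto $U_0=U$. Let $K$ be the set of points whose orbit stays in $Y$. By \eqref{e:images},
$$X\setminus K=U'\cup\bigcup_{j\ge0}U_j.$$

For $s\in\T$, let $\iota^\pm(s)\in K$ be the limit in $X$ of $\pi^{-1}(s')$ as $s'\to s^\pm$. These points make up $K$, and $f(\iota^\pm(s))=\iota^\pm(s+\rho)$. We have $\iota^+(s)=\iota^-(s)$ unless $s=-j\rho$ with $j\ge-2$. For $s=0,\rho,2\rho$, the pairs $(\iota^-(s),\iota^+(s))$ are $(b',0)$, $(b,a)$ and $(-c_2,c_2)$. Thus $K$ is a minimal set containing the critical point. The following is immediate from \eqref{e:images}, by induction.

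\begin{lemm}\label{l:arc}
Let $T$ be an interval contained in one of the $Y_i$. If no interior point of $T$ has phase $-j\rho$ with $1\le j<m$, then $f^m$ is injective on $T$.
\end{lemm}

\subsection{Proof of Theorem~\ref{t:LD}}
\

\partn{1} Suppose $f$ has a restrictive interval of period $s\ge2$. Then $c_n$ can be close to $0$ only when $s$ divides $n$. But $\{n\rho\}$ is arbitrarily small for suitable $n\equiv1\pmod s$, and then $c_n$ is arbitrarily close to $\iota^+(0)=0$. So $f$ is not renormalizable. It is therefore conjugate to a tent map of slope greater than $\sqrt2$, and is topologically exact on $X$.

\partn{2} The \emph{positive side} of $z\in K$ is its right side if $z\in Y_1\cup Y_2$, and its left side if $z\in Y_3$. The map $f$ takes the positive side of $z$ to the positive side of $f(z)$. By exactness, there is $\sigma>0$ such that every interval in $X$ having an iterate of length at most $\sigma$ is shorter than $a-b$.

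Let $z\in K$ and $n\ge0$. We claim that $f^n$ maps some interval $L_n(z)\subset X$, with endpoint $z$ and on its positive side, homeomorphically onto the interval of length $\sigma$ on the positive side of $f^n(z)$. Indeed, pull the latter interval back along the orbit of $z$. Each of the intervals obtained is shorter than $a-b$ and lies on the positive side of a point of $K$. So it is contained in $X$, and can contain the critical value $a$ only as its endpoint in $K$. Hence the next inverse branch is defined on it, which proves the claim. The same reason shows that $f^n$ has no critical point in $L_n(z)$ if the orbit of $z$ avoids $0$.

\partn{3} Let $n_1<n_2<\cdots$ be the times at which $\{n\rho\}$ reaches a new minimum. Put $\xi_k:=c_{n_k}$ and $D_n:=|Df^n(c_1)|$. For large $k$ we have $\xi_k\in Y_2$, and $\xi_k\to0$. We claim that
\begin{equation}\label{e:closest}
D_{n_k}=2\xi_kD_{n_k-1}\to\infty.
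\end{equation}

The interval $(b',\xi_k]$ contains none of the critical values $c_1,\dots,c_{n_k-1}$ of $f^{n_k-1}$. Together with part 2, this shows that $f^{n_k-1}$ maps a neighborhood of $c_1$ in $\R$ diffeomorphically onto $(b',\sigma)$. By the Koebe principle there is $\sigma_1>0$ such that the distortion on the preimage of $[-\sigma_1,\sigma_1]$ is at most $2$, for all large $k$. Hence, if $k$ is large, $x\ge0$ and $D_{n_k-1}x^2\le\sigma_1/4$, then $f^{n_k}$ is increasing on $[0,x]$ and
$$\xi_k\le f^{n_k}(x)\le\xi_k+D_{n_k}x^2/\xi_k.$$

Suppose $D_{n_k}\le M$ along a subsequence. For each fixed $R$ and all large $k$ in it, $f^{n_k}$ is then increasing on $[0,R\xi_k]$, and maps this interval into $[0,(1+MR^2)\xi_k]$. So for each fixed $J$ and large $k$, the point $c_{Jn_k}$ is in $Y_2$ and $f^{n_k}$ is injective on $[0,c_{Jn_k}]$.

The phases of this interval fill an arc of length $J\{n_k\rho\}\ge Jc/n_k$. Since $\rho$ is of bounded type, the points $-i\rho$ with $1\le i<n$ are $O(1/n)$-dense in $\T$. If $J$ is large enough, one of them, with $i<n_k$, is interior to this arc. Then $(0,c_{Jn_k})$ contains a point mapped to $0$ by $f^i$. This contradicts injectivity, and proves \eqref{e:closest}.

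\partn{4} Let $k$ be large and $n_k\le n<n_{k+1}$. Put $m=n-n_k$ and $z=f(\xi_k)$, so that $D_n=D_{n_k}|Df^m(z)|$. If $0<\{-j\rho\}<\{n_k\rho\}$, then $\{(n_k+j)\rho\}<\{n_k\rho\}$, so $j\ge n_{k+1}-n_k>m$ when $j\ge1$. By Lemma~\ref{l:arc}, $f^{m+1}$ is injective on $[0,\xi_k]$. Hence $f^m$ has no critical point in $[z,c_1]$.

It has none in $L_m(z)$ either, and this interval lies to the left of $z$. Moreover $L_m(z)$ contains a point at which $|Df^m|\ge\sigma/|X|$. The minimum principle gives
$$D_n\ge D_{n_k}\min\{D_m,\sigma/|X|\}.$$
Since $m<n$, and $D_{n_k}\ge1$ for large $k$, induction shows that $\inf_nD_n>0$. The same inequality and \eqref{e:closest} then give $D_n\to\infty$. \qed

\section{A stably maximizing measure}\label{s:stable}

This section contains the proof of Theorem~\ref{t:stable}. Let $\mu$ be the image of the Lebesgue measure on $\T$ by $\iota^+$. It is invariant, non-atomic, and supported on $K$.

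Let $\theta_n$ be the maximal length of an interval in $X$ on which $f^n$ is injective. The image of such an interval is a union of boundedly many intervals shorter than $r_0$. So Theorem~\ref{t:LD} and Fact~\ref{f:shrinking} give
\begin{equation}\label{e:laps}
\theta_n=O(n^{-\beta})\quad\text{for every }\beta>0.
\end{equation}
Fix $\alpha\in(0,1]$ and $\psi$ with $\|\psi\|_\alpha\le1$. Below, $C$ denotes constants that depend only on $f$ and $\alpha$.

\subsection{The cohomological equation}

We use the sawtooth function, as in Hecke's classical proof that an arc of length $\{j\rho\}$ has bounded remainder.

\begin{lemm}\label{l:cohomology}
There is a Borel function $h:K\to\R$ with $|h|\le C$ and $\psi-\mu(\psi)=h\circ f-h$ on $K$. Moreover, for $s_0\in\{\rho,3\rho\}$ and $0<t<1$,
\begin{equation}\label{e:phase lipschitz}
|h(\iota^\pm(s_0+t))-h(\iota^+(s_0))|\le Ct.
\end{equation}
\end{lemm}

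\begin{proof}
Put $\Psi:=\psi\circ\iota^+$. This function is right-continuous, with left limits $\psi\circ\iota^-$. For $j\ge-2$, let $d_j$ be its jump at $-j\rho$. For $j\ge1$ we have $|d_j|\le|U_j|^\alpha\le\theta_j^\alpha$.

The points $-j\rho$ with $-2\le j<m$ cut $\T$ into $m+2$ open arcs. By Lemma~\ref{l:arc}, the oscillation of $\Psi$ on each of them is at most $\theta_m^\alpha$. Since $m\theta_m^\alpha\to0$ by \eqref{e:laps}, the increment of $\Psi$ over any arc equals the sum of its jumps on that arc. In particular $\sum_jd_j=0$.

Put $\varsigma(s):=\{s\}-1/2$. Comparing increments and averages, we obtain
$$\Psi(s)-\mu(\psi)=-\sum_{j\ge-2}d_j\,\varsigma(s+j\rho).$$
Put $\gamma_i:=\sum_{j>i}d_j$. Then $\gamma_{-3}=0$ and $d_j=\gamma_{j-1}-\gamma_j$. By \eqref{e:laps},
\begin{equation}\label{e:moment}
\sum_{i\ge-2}(|i|+3)|\gamma_i|\le C.
\end{equation}
So the function $H(s):=-\sum_{i\ge-2}\gamma_i\,\varsigma(s+i\rho)$ is bounded by $C$, and satisfies $H(s+\rho)-H(s)=\Psi(s)-\mu(\psi)$. It is continuous wherever $\iota^+=\iota^-$. Hence the formula $h(\iota^\pm(s)):=H(s^\pm)$ defines a function on $K$, and this function solves the equation.

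The left-hand side of \eqref{e:phase lipschitz} is at most $t\sum_i|\gamma_i|$, plus the sum of $|\gamma_i|$ over those $i$ for which $0<\{-i\rho-s_0\}\le t$. By \eqref{e:diophantine}, each such $i$ satisfies $|i|+3\ge c/t$. Thus \eqref{e:phase lipschitz} follows from \eqref{e:moment}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:stable}}
\

\partn{1} Put $E:=U\cup U'=X\setminus Y$. Define $P:X\to K$ as follows. On $K$ it is the identity. For $x\in E$, the point $P(x)$ is the nearest endpoint of the component of $E$ containing $x$, with any fixed choice at the midpoints. For $x\in U_j$ with $j\ge1$, it is the endpoint of $U_j$ that $f^j$ maps to $P(f^j(x))$. Then $P\circ f=f\circ P$ on $Y$. By Lemma~\ref{l:cohomology},
$$\psi-\mu(\psi)-(h\circ P\circ f-h\circ P)=(\psi-\psi\circ P)+(h\circ f\circ P-h\circ P\circ f).$$

For $x\in E$, let $T_0(x)$ be the interval joining $x$ to $P(x)$. For $x\in U$ and $j\ge1$, let $T_j(x)$ be the preimage of $T_0(x)$ by $f^j$ in $\overline{U_j}$. For $x\in U'$ and $j\ge1$, put $T_j(x)=\emptyset$. Define
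$$\Phi(x):=\sum_{j\ge0}|T_j(x)|^\alpha+|h(f(P(x)))-h(P(f(x)))|,\qquad x\in E.$$
By \eqref{e:laps} we have $\Phi\le C$. If $\nu$ is invariant, then $f^j_*(\nu|_{U_j})\le\nu|_U$. Integrating the identity above therefore gives
\begin{equation}\label{e:cost}
|\nu(\psi)-\mu(\psi)|\le\int_E\Phi\,d\nu.
\end{equation}

\partn{2} We estimate $\Phi$ near the boundary of $E$. Fix a small $\eta>0$, and let $x\in E$ satisfy $|x-P(x)|<\eta$. According as $P(x)$ is $0$, $-c_2$, $b$ or $b'$, put $k=1$, $1$, $2$ or $3$.

The map $f^k$ takes $T_0(x)$ homeomorphically onto an interval on the positive side of a point $z$. If $P(x)=0$, then $z=a=\iota^+(\rho)$ and the interval lies in $Y_3$. In the other three cases, $z=c_3=\iota^+(3\rho)$ and the interval lies in $Y_1$. Let $s_0\in\{\rho,3\rho\}$ be the phase of $z$. The phase of $f^k(x)$ is then $s_0+t(x)$, where $t(x)>0$ is small. We claim that
\begin{equation}\label{e:local cost}
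\Phi(x)\le Ct(x).
\end{equation}

Put $m=\lfloor c/t(x)\rfloor-3$, which is large when $\eta$ is small. By \eqref{e:diophantine}, the arc $(s_0,s_0+t(x)]$ contains no point $-j\rho$ with $1\le j<m$. By Lemma~\ref{l:arc}, $f^m$ is injective on $f^k(T_0(x))$. So $f^{j+m}$ is injective on $T_j(x)$, and \eqref{e:laps} gives
$$\sum_{j\ge0}|T_j(x)|^\alpha\le\sum_{i\ge m}\theta_i^\alpha\le C/m\le Ct(x).$$
If $P(x)$ is $b$ or $b'$, then $P(f(x))=f(P(x))$ and the last term of $\Phi(x)$ vanishes. In the other two cases $f(P(x))=\iota^+(s_0)$, and $P(f(x))$ has phase $s_0+t(x)$. Then \eqref{e:phase lipschitz} applies. This proves \eqref{e:local cost}.

\partn{3} We now define $\chi$. Cut the circle at the point where $-c_2$ is glued to $c_2$, and lift $\pi$ to a real function $\tilde\pi$ on $[c_2,b]\cup Y_3$. This function is monotone in the positive direction, and $\tilde\pi(-c_2)=\tilde\pi(c_2)+1$. Put $\vartheta:=\tilde\pi\circ P$. It agrees with $\tilde\pi$ outside $U'$. The map $f$ moves the points of $Y_1\cup Y_2$ forward along the cut circle, and those of $Y_3$ backward. So $\vartheta\circ f-\vartheta$ equals $\rho$ on $Y_1\cup Y_2$, and $\rho-1$ on $Y_3$.

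Let $\chi_0\ge0$ be a Lipschitz function equal to $0$ near $Y_1\cup Y_2$ and to $1$ near $Y_3$. We assume that $\eta$ was chosen small with respect to these neighborhoods; it depends only on $f$. Put
$$\chi:=\chi_0+\frac3\eta\dist(\cdot,Y),\qquad\Delta:=\chi-\rho+\vartheta\circ f-\vartheta.$$
Then $\Delta=0$ on $Y$. Hence $\mu(\chi)=\rho$, and for every invariant $\nu$,
\begin{equation}\label{e:defect}
\int\Delta\,d\nu=\nu(\chi)-\mu(\chi).
\end{equation}

If $\dist(x,Y)\ge\eta$, then $\Delta(x)\ge1$. Suppose instead that $x\in E$ is within $16\eta$ of $P(x)$. Then $\chi_0(x)=\chi_0(P(x))$, $\vartheta(x)=\vartheta(P(x))$ and $\Delta(P(x))=0$, so
$$\Delta(x)\ge\vartheta(f(x))-\vartheta(f(P(x))).$$
The right-hand side is zero if $P(x)$ is $b$ or $b'$. If $P(x)$ is $0$ or $-c_2$, it is the positive phase displacement from $f(P(x))$ to $f(x)$. Thus $\Delta\ge0$ on $X$. Since $|Df|\le4$, we also obtain $t(x)\le\Delta(f^{k-1}(x))$ in each of the four cases of part 2.

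Combining this with \eqref{e:local cost} and $\Phi\le C$, we conclude that
$$\Phi\le C\,(\Delta+\Delta\circ f+\Delta\circ f^2)\quad\text{on }E.$$
Inequality \eqref{e:stable} now follows from \eqref{e:cost}, \eqref{e:defect} and the invariance of $\nu$. The function $\chi$ does not depend on $\alpha$ or $\psi$, so the proof is complete. \qed

\end{document}
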